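\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\form}{\mathcal E}
\newcommand{\dom}{\mathcal F}

\title{Boundedness and continuity of permanental processes
with nonsymmetric kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\theta$ be a permanental process with index $\beta>0$ and kernel $K$.
Neither symmetry of $K$ nor infinite divisibility of $\theta$ is assumed. We
construct from $K$ a symmetric reference kernel, which is the covariance of a
Gaussian process $G$, and we show that $\theta$ is bounded, continuous at a
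point, or continuous, if and only if $G$ is. This answers a question of
Eisenbaum and Kaspi. In particular, the majorizing measure condition that Marcus
and Rosen found to be sufficient for continuity is also necessary. The expected
supremum of $\sqrt\theta$ is determined up to constants, which are universal
when $\beta\ge1/2$. The proofs rest on a way of producing majorizing measures
that uses only two-dimensional distributions. When $K$ is the Green function of
a lower bounded semi-Dirichlet form, $G$ may be replaced by the Gaussian free
field of a reference symmetric form.
\end{abstract}

\section{Introduction}\label{sec1}

Let $T$ be a set, $K$ be a real function on $T\times T$ and $\beta$ be a
positive number. A family $\theta=\{\theta_x;x\in T\}$ of nonnegative random
variables is called a \emph{$\beta$-permanental process with kernel $K$} if
\begin{equation}\label{def}
\E\exp\Bigl(-\sum_{x\in F}\lambda_x\theta_x\Bigr)
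=\det\bigl(I+\operatorname{diag}(\lambda)K_F\bigr)^{-\beta},
\qquad \lambda\in[0,\infty)^F,
\end{equation}
for every finite $F\subset T$, where $K_F$ is the restriction of $K$ to
$F\times F$. Our aim is to decide from $K$ when the paths of $\theta$ are
bounded and when they are continuous.

These distributions were introduced by Vere-Jones \cite{VJ}. If $K$ is a
covariance and $\beta=1/2$, then $2\theta$ is the square of a Gaussian process,
whose regularity was characterized by Talagrand \cite{T87} in terms of
majorizing measures. Eisenbaum and Kaspi \cite{EK} showed that the finite
potential density of a transient Markov process, symmetric or not, is an
admissible kernel for every $\beta>0$, and that $\theta$ then replaces the
Gaussian square in Dynkin's isomorphism theorem. Such processes are the
occupation fields of Markov loop soups \cite{LJ}. For the problem of describing
all admissible kernels, see Eisenbaum \cite{E17}.

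As recorded in the introduction of \cite{MR13}, Eisenbaum and Kaspi asked for
necessary and sufficient conditions for the continuity and the boundedness of
permanental processes. Marcus and Rosen gave sufficient conditions, for
$\beta=1/2$ in \cite{MR13} and for all $\beta$ in \cite{MR18}, by means of the
function
\begin{equation}\label{d}
d(x,y)=\Bigl(K(x,x)+K(y,y)-2\sqrt{K(x,y)K(y,x)}\Bigr)^{1/2}.
\end{equation}
On a compact metric space, their condition for continuity is that $d$ be
continuous and that some probability measure $\mu$ satisfy
\begin{equation}\label{mm}
\lim_{\varepsilon\downarrow0}\ \sup_{x\in T}\int_0^\varepsilon
\Bigl(\log\frac1{\mu\{y:d(x,y)\le t\}}\Bigr)^{1/2}dt=0.
\end{equation}
In the opposite direction, they obtained in \cite{MR17} a lower bound of Sudakov
type when the matrices $K_F^{-1}$ are $M$-matrices. It is expressed through the
diagonal entries of these inverses, and it leaves a gap with \eqref{mm}. As far
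as we know, the question has remained open, even for potential densities.

Our results have a parallel in the treatment of nonsymmetric jump kernels by Fukushima
and Uemura \cite{FU}. They split a kernel into its symmetric and anti-symmetric
parts, absorb the latter in quadratic estimates, and arrive at a symmetric
\emph{reference form}. Properties that can be expressed by quadratic quantities,
such as the polarity of a set, are then inherited from the reference form. For
$\theta$, write $K_s$ and $K_a$ for the symmetric and
anti-symmetric parts of $K$ and set
\begin{equation}\label{S}
S(x,y):=\frac{K_s(x,y)^2-K_a(x,y)^2}{\sqrt{K(x,x)K(y,y)}}
=\frac{K(x,y)K(y,x)}{\sqrt{K(x,x)K(y,y)}},
\end{equation}
with $S(x,y)=0$ if the denominator vanishes. We check in Section \ref{sec2} that
$S$ is the covariance of a centered Gaussian process $G$ whose canonical
distance is comparable to $d$. We call $G$ the \emph{reference Gaussian process}
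of $\theta$.

For a given $\beta$, the kernel $S$ determines the two-dimensional distributions
of $\theta$, but in general not the higher ones. We therefore need a
proof of the lower bound in Talagrand's theorem that uses nothing beyond second
moments of functions of single coordinates. This is supplied by Theorem
\ref{main} in Section \ref{sec3}. Two earlier ideas enter its proof. Berman
\cite{Be} deduced the unboundedness of Gaussian paths from the mean square decay
of the Fourier transform of an occupation measure. Liu \cite{Liu} reduced
general index sets to homogeneous ones by adding up independent copies of a
process along all permutations of a list of points. We combine them with the
logarithmic integral of a characteristic function.

In Section \ref{sec4} we prove that, for countable $T$ and with a universal
constant $C$,
\begin{equation}\label{two}
\frac{1\wedge\beta}{C}\bigl(w+\sqrt\beta\,\sigma\bigr)
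\le\E\sup_{x\in T}\sqrt{\theta_x}\le Cw+\sqrt\beta\,\sigma,
\end{equation}
where
\[
w:=\E\sup_{x\in T}|G_x|,\qquad \sigma:=\sup_{x\in T}\sqrt{K(x,x)}.
\]
Moreover, $\theta$ is almost surely bounded if $w<\infty$ and almost surely
unbounded otherwise. In Section \ref{sec5} we show that $\theta$ and $G$ are
continuous together, at a given point as well as on a compact space. Thus
\eqref{mm} is necessary. The sufficiency statements are essentially those of
\cite{MR13,MR18}; the new results are the lower bounds and the necessity
statements.

Section \ref{sec6} returns to the setting of \cite{FU}. When $K$ is the Green
function of a lower bounded semi-Dirichlet form, the term $K_a^2$ in \eqref{S}
is absorbed by the sector condition, and $\theta$ is bounded or continuous
exactly when the free field of the reference form is.

The letter $C$ denotes universal constants whose value may change from one
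occurrence to the next.

\section{Construction of a reference Gaussian process from $K$}\label{sec2}

Fix $x,y\in T$ and put $a=K(x,x)$, $b=K(y,y)$, $c=K(x,y)K(y,x)$. By \eqref{def},
\begin{equation}\label{pair}
\E e^{-\lambda\theta_x-\lambda'\theta_y}
=\{(1+a\lambda)(1+b\lambda')-c\lambda\lambda'\}^{-\beta},
\qquad\lambda,\lambda'\ge0,
\end{equation}
also when $x=y$. This is the only consequence of \eqref{def} that we need in
Sections \ref{sec2}--\ref{sec5}. These laws are Kibble's bivariate gamma
distributions \cite{Ki}, and the next lemma collects known facts about them
(cf.\ \cite{VJ,MR13}).

All gamma variables below have scale $1$. We write
$(\beta)_n=\Gamma(\beta+n)/\Gamma(\beta)$. The normalized Laguerre polynomials
\begin{equation}\label{lag}
P_n(z)=\Bigl(\frac{(\beta)_n}{n!}\Bigr)^{1/2}
\sum_{j=0}^n\binom nj\frac{(-z)^j}{(\beta)_j},\qquad n\ge0,
\end{equation}
form an orthonormal basis in $L^2$ of the gamma law of shape $\beta$. For
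$0\le r\le1$, we call $(U,V)$ an \emph{$r$-pair} if its Laplace transform is the
right-hand side of \eqref{pair} with $a=b=1$ and $c=r$. In a $1$-pair, $U=V$.

\begin{lemma}\label{kibble}
\textup{(i)} We have $a,b\ge0$ and $0\le c\le ab$. Put $r=c/(ab)$ if $ab>0$ and
$r=0$ otherwise. Then $(\theta_x,\theta_y)$ has the law of $(aU,bV)$ for an
$r$-pair $(U,V)$.

\textup{(ii)} For $r<1$, an $r$-pair can be realized together with an integer
valued variable $N\ge0$ so that, given $N$, the variables $U/(1-r)$ and
$V/(1-r)$ are independent gamma variables of shape $\beta+N$.

\textup{(iii)} For an $r$-pair, $\E[P_m(U)P_n(V)]$ equals $r^n$ if $m=n$ and $0$
otherwise.
\end{lemma}

\begin{proof}
(i) Taking $\lambda'=0$ shows that $a\ge0$ and that $\theta_x$ is distributed as
$a$ times a gamma variable; the same applies to $b$. If $ab=0$, one of the two
variables vanishes, so $c=0$. If $ab>0$, the left-hand side of \eqref{pair} is
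finite, positive and real analytic on $\{\lambda>-1/a,\ \lambda'>0\}$. Hence the
polynomial in braces is positive there. Letting $\lambda\downarrow-1/a$ gives
$c\ge0$, and letting $\lambda=\lambda'\to\infty$ gives $c\le ab$. The last
assertion follows from \eqref{pair}.

(ii) Take $\PP(N=n)=(1-r)^\beta(\beta)_nr^n/n!$. With
$z=(1+(1-r)\lambda)(1+(1-r)\lambda')$, the Laplace transform of the pair so
constructed is $\E z^{-\beta-N}=((z-r)/(1-r))^{-\beta}$, as required.

(iii) The generating function of the polynomials $((\beta)_n/n!)^{1/2}P_n(z)$ is
$(1-s)^{-\beta}e^{-zs/(1-s)}$. For small $s,t$, the product of its values at
$(U,s)$ and $(V,t)$ has mean $(1-rst)^{-\beta}$. Compare the coefficients of
$s^mt^n$.
\end{proof}

By \eqref{pair}, $\operatorname{Cov}(\theta_x,\theta_y)=\beta c$. Hence $S$ is
the covariance of the variables $\theta_x/\sqrt{\beta K(x,x)}$, understood to be
$0$ where $K(x,x)=0$. So there is a centered Gaussian process $G$ with
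covariance $S$, and $\E G_x^2=K(x,x)$. Let
$\delta(x,y)=(\E(G_x-G_y)^2)^{1/2}$. Since $S(x,y)=r\sqrt{ab}$,
\begin{equation}\label{delta}
\delta(x,y)^2=(\sqrt a-\sqrt b)^2+2\sqrt{ab}\,(1-r).
\end{equation}
The same formula with $\sqrt r$ in place of $r$ gives $d(x,y)^2$. Therefore
\begin{equation}\label{ref}
d(x,y)\le\delta(x,y)\le\sqrt2\,d(x,y).
\end{equation}

\begin{prop}\label{subg}
Put $Z_x=\sqrt{\theta_x}-\sqrt{\beta K(x,x)}$. Then, for every $\beta>0$,
\[
\PP\bigl(|Z_x-Z_y|>u\,\delta(x,y)\bigr)\le6e^{-u^2/9},\qquad u>0.
\]
\end{prop}

\begin{proof}
Let $Y$ be a gamma variable of shape $s>0$. Its Chernoff exponent at a point
$t>0$ is $t-s-s\log(t/s)$, which is at least $(\sqrt t-\sqrt s)^2$ because
$\log z\le2(\sqrt z-1)$. Hence
\begin{equation}\label{chern}
\PP(|\sqrt Y-\sqrt s|>u)\le2e^{-u^2},\qquad u>0.
\end{equation}
Suppose $a\ge b$. By Lemma \ref{kibble}(i), $Z_x-Z_y$ has the law of
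\[
(\sqrt a-\sqrt b)(\sqrt U-\sqrt\beta)+\sqrt b\,(\sqrt U-\sqrt V).
\]
By Lemma \ref{kibble}(ii), $\sqrt U-\sqrt V=\sqrt{1-r}\,(W_1-W_2)$, where $W_1$
and $W_2$ obey the tail bound in \eqref{chern}; for $r=1$ take $W_1=W_2=0$. By
\eqref{delta}, neither $\sqrt a-\sqrt b$ nor $\sqrt{b(1-r)}$ exceeds
$\delta(x,y)$. A union bound over the three terms completes the proof.
\end{proof}

We shall use four classical results on a centered Gaussian process
$X=\{X_x;x\in T\}$ with canonical pseudo-metric
$\rho(x,y)=(\E(X_x-X_y)^2)^{1/2}$. For any pseudo-metric $\rho$ and probability
measure $\mu$, we put
\begin{equation}\label{I}
I_\mu(x)=\int_0^\infty
\Bigl(\log\frac1{\mu\{y:\rho(x,y)\le t\}}\Bigr)^{1/2}dt.
\end{equation}

\begin{itemize}
\item[(G.1)] (Fernique; \cite[Chapter 11]{LT}) If $T$ is finite, then
$\E\max_xX_x\le C\max_xI_\mu(x)$ for every probability measure $\mu$ on $T$.

\item[(G.2)] (Talagrand \cite{T87}; \cite[Chapter 12]{LT}) Let $Z$ be a real
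process with $\PP(|Z_x-Z_y|>u\rho(x,y))\le6e^{-u^2/9}$ for all $x,y$ and $u>0$.
If $T$ is countable, then $\E\sup_{x,y}|Z_x-Z_y|\le C\,\E\sup_xX_x$. If $T$ is a
compact metric space and $X$ has a continuous version, then so has $Z$.

\item[(G.3)] (\cite[Chapter 3]{LT}) If $T$ is countable and
$\sup_x|X_x|<\infty$ with positive probability, then $\E\sup_x|X_x|<\infty$.

\item[(G.4)] (It\^o and Nisio \cite{IN}) Let $T$ be a compact metric space.
Suppose that, for each $o\in T$ and each countable $T_0\ni o$, the restriction
of $X$ to $T_0$ is almost surely continuous at $o$. Then $X$ has a continuous
version.
\end{itemize}

We also note that, by the symmetry of $X$,
\begin{equation}\label{sym}
\E\sup_x|X_x-X_o|\le2\,\E\sup_xX_x,\qquad o\in T,
\end{equation}
for countable $T$. To bound $\sup_x|Z_x|$ by (G.2), we adjoin to $T$ a point
$\partial$ at which all kernels and processes vanish.

\section{Majorizing measures from second moments}\label{sec3}

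This section does not involve permanental processes. We begin with a classical
bound.

\begin{lemma}\label{logint}
Let $\phi$ be the characteristic function of a probability measure carried by an
interval of length $\ell$. Then
\[
\int_0^\infty\bigl(-\log|\phi(\xi)|^2\bigr)\frac{d\xi}{\xi^2}\le\pi\ell.
\]
\end{lemma}

\begin{proof}
A translation does not change $|\phi|$, so we may take the interval to be
$[0,\ell]$. Then $\phi$ is entire and bounded by $1$ on the upper half-plane.
The Poisson inequality for bounded analytic functions \cite[Chapter II]{Ga}
gives, for $t>0$,
\[
-\ell t\le\log\phi(it)\le\frac t\pi\int_{-\infty}^\infty
\frac{\log|\phi(\xi)|}{\xi^2+t^2}\,d\xi .
\]
Divide by $t$, let $t\downarrow0$ by monotone convergence, and use that $|\phi|$
is even on the real line.
\end{proof}

Let $(T,\rho)$ be a finite pseudo-metric space whose diameter is at most $D$,
where $D>0$. Let $f_x(\xi)$, $x\in T$, $\xi>0$, be bounded complex random
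variables and let $A$ be an event with $\PP(A)\ge p>0$. We impose two
conditions, with constants $\ell\ge0$, $c_0\ge1$ and $h\in(0,\infty]$.

\begin{itemize}
\item[(M.1)] For each $\omega\in A$ there is an interval of length $\ell$ such
that, for every $x\in T$, the function $\xi\mapsto f_x(\xi,\omega)$ agrees on
$(0,\infty)$ with the characteristic function of a probability measure on that
interval.

\item[(M.2)] For all $x,y\in T$ and $\xi>0$,
\[
\bigl|\E[f_x(\xi)\overline{f_y(\xi)}]\bigr|
\le c_0\bigl(e^{-\xi^2\rho(x,y)^2}+e^{-h\xi}\bigr).
\]
\end{itemize}

\begin{theorem}\label{main}
Assume \textup{(M.1)}, \textup{(M.2)} and
\[
\Lambda:=\pi\ell+2D\sqrt{\log(3ec_0/p)}<h .
\]
Then there is a probability measure $\mu$ on $T$ with
$\max_{x\in T}I_\mu(x)\le\Lambda/2$.
\end{theorem}

\begin{proof}
We first show that, for every probability measure $\mu$ on $T$ with rational
masses,
\begin{equation}\label{some}
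I_\mu(x)\le\Lambda/2\qquad\text{for some }x\text{ with }\mu(\{x\})>0.
\end{equation}
Choose a list $x_1,\dots,x_n$, with repetitions, whose empirical measure is
$\mu$. For $x$ in this list, denote the integrand of \eqref{I} by $g_x(t)$. It
is finite, nonincreasing in $t$, and zero for $t\ge D$. Put
\[
Q_x(\xi)=\sup_{t>0}\bigl(g_x(t)^2\wedge\xi^2t^2\bigr),\qquad
R_x(\xi)=Q_x(\xi)\wedge h\xi .
\]
Both functions are nondecreasing in $\xi$ and are at most $D^2\xi^2$. Write
$H_\xi(x,y)=\E[f_x(\xi)\overline{f_y(\xi)}]$. Treating separately the points $y$
with $\rho(x,y)\le t$ and those with $\rho(x,y)>t$, we get from (M.2)
\[
\int|H_\xi(x,y)|\,\mu(dy)
\le c_0\bigl(e^{-g_x(t)^2}+e^{-\xi^2t^2}+e^{-h\xi}\bigr)
\]
for every $t>0$. Consequently
\begin{equation}\label{row}
\frac1n\sum_{l=1}^n|H_\xi(x,x_l)|\le3c_0\,e^{-R_x(\xi)}.
\end{equation}

Take independent copies $(f^{(j)},A^{(j)})$, $1\le j\le n$, of $(f,A)$ and
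define
\[
\Phi(\xi)=\frac1{n!}\sum_{\tau}\prod_{j=1}^nf^{(j)}_{x_{\tau(j)}}(\xi),
\]
where $\tau$ runs over the permutations of $\{1,\dots,n\}$. By independence,
\begin{align*}
\E|\Phi(\xi)|^2
&=\frac1{(n!)^2}\sum_{\tau,\tau'}\prod_{j=1}^nH_\xi(x_{\tau(j)},x_{\tau'(j)})
=\frac1{n!}\sum_\tau\prod_{j=1}^nH_\xi(x_j,x_{\tau(j)})\\
&\le\frac1{n!}\prod_{j=1}^n\sum_{l=1}^n|H_\xi(x_j,x_l)|
\le(3ec_0)^n\exp\Bigl(-\sum_{j=1}^nR_{x_j}(\xi)\Bigr).
\end{align*}
The last step uses \eqref{row} and $n^n\le e^nn!$. Let $\E^*$ denote conditional
expectation given the event $A^*=\bigcap_jA^{(j)}$, whose probability is at
least $p^n$. With $q=\log(3ec_0/p)$, Jensen's inequality yields
\begin{equation}\label{jensen}
\E^*\bigl[-\log|\Phi(\xi)|^2\bigr]\ge-\log\bigl(p^{-n}\E|\Phi(\xi)|^2\bigr)
\ge\sum_{j=1}^nR_{x_j}(\xi)-nq .
\end{equation}

On $A^*$, each product in the definition of $\Phi$ is the characteristic
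function of a convolution carried by the sum of the $n$ intervals given by
(M.1). This sum does not depend on $\tau$. Thus $\Phi$ is the characteristic
function of a probability measure on an interval of length $n\ell$. In
particular, on $A^*$ it is continuous in $\xi$, it satisfies $|\Phi|\le1$, and
Lemma \ref{logint} applies to it. Integrate \eqref{jensen} against
$\xi^{-2}d\xi$ over $(\xi_0,\infty)$, where $\xi_0=\sqrt q/D$, and use
$R_x(\xi)\le D^2\xi^2$ on $(0,\xi_0]$. By Tonelli's theorem,
\[
\frac1n\sum_{j=1}^n\int_0^\infty R_{x_j}(\xi)\frac{d\xi}{\xi^2}
\le\pi\ell+\frac q{\xi_0}+D^2\xi_0=\Lambda .
\]
Hence some point $x$ of the list satisfies
$\int_0^\infty R_x(\xi)\xi^{-2}d\xi\le\Lambda$.

For this point, $R_x=Q_x$. Indeed, if $Q_x(\xi_1)\ge h\xi_1$ for some $\xi_1>0$,
then $R_x\ge h\xi_1$ on $[\xi_1,\infty)$, and the last integral would be at
least $h>\Lambda$. Next, the set $\{t>0:g_x(t)>\xi t\}$ is an interval with
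endpoints $0$ and $t(\xi)\ge0$, and $Q_x(\xi)\ge\xi^2t(\xi)^2$. Therefore
\[
\Lambda\ge\int_0^\infty t(\xi)^2\,d\xi
=\int_0^\infty\!\!\int_0^\infty2t\,1_{\{\xi<g_x(t)/t\}}\,d\xi\,dt=2I_\mu(x),
\]
which proves \eqref{some}.

It remains to pass from \eqref{some} to one measure that serves all points.
Steps of this kind go back to Fernique and are standard in the theory of
majorizing measures. In the simplex of probability measures on $T$, the sets
$\mathcal C_x=\{\mu:I_\mu(x)\le\Lambda/2\}$ are closed, by Fatou's lemma. By
\eqref{some} and the density of rational points, for each nonempty $F\subset T$
the face of measures carried by $F$ lies in $\bigcup_{x\in F}\mathcal C_x$. The
Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} states that closed sets with
this covering property have a common point. Such a point is the required
measure.
\end{proof}

\begin{remark}
Let $X$ be a real process on $T$ such that each increment $X_x-X_y$ is centered
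normal with variance $2\rho(x,y)^2$. Theorem \ref{main} applies with
$f_x(\xi)=e^{i\xi X_x}$, $A=\{\max X-\min X\le\ell\}$, $c_0=1$ and $h=\infty$.
Thus the lower bound in Talagrand's theorem holds for $X$ even if it is not
jointly Gaussian.
\end{remark}

\section{Boundedness of permanental processes}\label{sec4}

Suppose first that $\beta\ge1/2$. Then $(\beta)_j\,j!\ge(1/2)_j\,j!=(2j)!/4^j$,
so
\begin{equation}\label{cosh}
\sum_{j\ge0}\frac{z^j}{(\beta)_j\,j!}\le\cosh(2\sqrt z)\le e^{2\sqrt z},
\qquad z\ge0.
\end{equation}
We shall apply Theorem \ref{main} to the Bessel type function
\[
\Psi(z)=\sum_{j\ge0}\frac{(-z)^j}{(\beta)_j\,j!}.
\]

\begin{lemma}\label{bessel}
Let $\beta\ge1/2$.

\textup{(i)} For $u\ge0$, $\xi\mapsto\Psi(\xi^2u)$ is the characteristic
function of a probability measure on $[-2\sqrt u,2\sqrt u]$.

\textup{(ii)} For $x,y\in T$ and $s>0$,
\[
0\le\E[\Psi(s\theta_x)\Psi(s\theta_y)]\le e^{-s\,d(x,y)^2}.
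\]
\end{lemma}

\begin{proof}
(i) Let $W$ be a symmetric random variable such that $W^2$ has the beta law with
parameters $1/2$ and $\beta-1/2$; for $\beta=1/2$ take $W^2=1$. Then
$\E W^{2j}=(1/2)_j/(\beta)_j$. Expanding the exponential gives
$\E e^{2i\xi\sqrt uW}=\Psi(\xi^2u)$.

(ii) Near the origin, the right-hand side of \eqref{pair} equals
\[
\sum_{j\ge0}\frac{(\beta)_j}{j!}(c\lambda\lambda')^j
(1+a\lambda)^{-\beta-j}(1+b\lambda')^{-\beta-j}.
\]
We compare Taylor coefficients and use $(\beta+j)_{m-j}=(\beta)_m/(\beta)_j$.
This gives
\[
\frac{\E[(-\theta_x)^m(-\theta_y)^n]}{(\beta)_m\,m!\,(\beta)_n\,n!}
=\sum_{j=0}^{m\wedge n}\frac{c^j}{(\beta)_j\,j!}\,
\frac{(-a)^{m-j}}{(m-j)!}\,\frac{(-b)^{n-j}}{(n-j)!}.
\]
Multiply by $s^{m+n}$ and sum over $m$ and $n$. The interchange with the
expectation is justified by \eqref{cosh}, since
$\E\exp(2\sqrt{s\theta_x}+2\sqrt{s\theta_y})<\infty$. We obtain
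\[
\E[\Psi(s\theta_x)\Psi(s\theta_y)]
=e^{-s(a+b)}\sum_{j\ge0}\frac{(cs^2)^j}{(\beta)_j\,j!}.
\]
By \eqref{cosh}, this lies between $0$ and $e^{-s(a+b-2\sqrt c)}$.
\end{proof}

Smaller indices are reduced to this case by the following observation: the sum
of $n$ independent copies of $\theta$ is $n\beta$-permanental with the same
kernel, and hence has the same reference process.

\begin{theorem}\label{bounded}
Let $\theta$ be a $\beta$-permanental process on a countable set $T$.

\textup{(i)} If $\beta\ge1/2$ and $\PP(\sup_x\sqrt{\theta_x}\le M)\ge p>0$ for
some finite $M$, then $\sigma<\infty$ and
\[
w\le C\bigl(M+\sigma\sqrt{\log(e/p)}\bigr).
\]

\textup{(ii)} The inequalities \eqref{two} hold for every $\beta>0$.

\textup{(iii)} For every $\beta>0$, the following are equivalent: $\theta$ is
bounded with positive probability; $\theta$ is almost surely bounded; $G$ is
almost surely bounded.
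\end{theorem}

\begin{proof}
(i) For a gamma variable $Y$ of shape $\beta$, we have
$\PP(K(x,x)Y\le M^2)\ge p$ for all $x$. Hence $\sigma<\infty$. We may assume
that $\sigma>0$ and, by monotone convergence, that $T$ is finite. Take
\[
\rho=\delta/\sqrt2,\qquad f_x(\xi)=\Psi(\xi^2\theta_x),\qquad
A=\{\max_x\sqrt{\theta_x}\le M\}.
\]
Since $S\ge0$, we have $\delta^2\le2\sigma^2$, and so we can take $D=\sigma$. By
Lemma \ref{bessel} and \eqref{ref}, conditions (M.1) and (M.2) hold with
$\ell=4M$, $c_0=1$ and $h=\infty$. Theorem \ref{main} and (G.1) give
\[
\E\max_xG_x\le C\bigl(M+\sigma\sqrt{\log(3e/p)}\bigr).
\]
Finally, $w\le\sigma+2\,\E\max_xG_x$ by \eqref{sym}.

(ii) Proposition \ref{subg} and (G.2), applied on $T\cup\{\partial\}$, give
$\E\sup_x|Z_x|\le Cw$. This proves the upper bound.

For the lower bound, assume that $m:=\E\sup_x\sqrt{\theta_x}$ is finite, and let
$\beta\ge1/2$. By H\"older's inequality,
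\[
\E\sqrt Y\ge(\E Y)^{3/2}(\E Y^2)^{-1/2}=\beta(\beta+1)^{-1/2}\ge\sqrt{\beta/3}.
\]
Hence $\sqrt\beta\,\sigma\le\sqrt3\,m$ and $\sigma\le\sqrt6\,m$. By Markov's
inequality, (i) applies with $M=2m$ and $p=1/2$, and it gives $w\le Cm$. If
$\beta<1/2$, apply what we have just proved to the sum of
$n=\lceil1/(2\beta)\rceil\le1/\beta$ independent copies. The expected supremum
of its square root is at most $nm$.

(iii) If $\theta$ is bounded with positive probability, so is the sum of any
finite number of independent copies. Then $w<\infty$ by (i), and $G$ is almost
surely bounded. If $G$ is almost surely bounded, then $w<\infty$ by (G.3). As
$\sigma\le\sqrt{\pi/2}\,w$, part (ii) shows that $\theta$ is almost surely
bounded.
\end{proof}

Two basic tools of the Gaussian theory now carry over.

\begin{cor}
\textup{(i)} If $d(x_j,x_l)\ge\varepsilon$ for $1\le j<l\le n$, then
\[
\E\max_j\sqrt{\theta_{x_j}}\ge C^{-1}(1\wedge\beta)\,\varepsilon\sqrt{\log n}.
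\]

\textup{(ii)} Let $\theta'$ be a second $\beta$-permanental process on the
countable set $T$, with kernel $K'$ and with $d'$ defined by \eqref{d}. If
$d'\le d$ and $K'(x,x)\le K(x,x)$ for all $x$, then
\[
\E\sup_x\sqrt{\theta'_x}\le\frac C{1\wedge\beta}\,\E\sup_x\sqrt{\theta_x}.
\]
\end{cor}

\begin{proof}
Combine \eqref{two} and \eqref{ref} with Sudakov's inequality
\cite[Chapter 3]{LT} for (i), and with (G.2) for the two reference processes on
$T\cup\{\partial\}$ for (ii).
\end{proof}

\section{Continuity of permanental processes}\label{sec5}

The function $\Psi$ detects the size of $\theta$, but not its oscillation around
a positive value. For the latter we would like to take
$f_x(\xi)=e^{i\xi\theta_x}$, but the second moments of these variables decay too
slowly. Condition (M.1) leaves us free to modify $f_x$ outside $A$, and we use
this freedom to insert cutoff functions of Ehrenpreis type (cf.\
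\cite[Section 1.4]{Ho}).

\begin{lemma}\label{cut}
Let $\beta\ge1/2$ and let $J\subset(0,\infty)$ be a compact interval. There are
finite constants $c_0\ge1$, $\kappa>0$, $h>0$ and Borel functions $\varphi_\xi$,
$\xi>0$, on $[0,\infty)$, depending only on $\beta$ and $J$, with the following
properties: $|\varphi_\xi|\le1$, $\varphi_\xi(u)=e^{i\xi u}$ for $u\in J$, and
\begin{equation}\label{cutbound}
\bigl|\E[\varphi_\xi(U)\overline{\varphi_\xi(V)}]\bigr|
\le e^{-\kappa^2\xi^2(1-r)}+c_0e^{-h\xi}
\end{equation}
for every $r\in[0,1]$ and every $r$-pair $(U,V)$.
\end{lemma}

\begin{proof}
Put $s=\frac13\min J$ and $h=s/(5e)$. For $\xi<1/h$ take
$\varphi_\xi(u)=e^{i\xi u}$; then \eqref{cutbound} holds as soon as $c_0\ge e$.

Let $\xi\ge1/h$ and $m=\lfloor h\xi\rfloor\ge1$. Denote by $J_t$ the closed
$t$-neighborhood of $J$ in $\mathbb R$. Let $\chi$ be the convolution of
$1_{J_{s/2}}$ with $m+1$ copies of the uniform density on the centered interval
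of length $s/(m+1)$. Then $\chi$ is of class $C^m$, $0\le\chi\le1$, $\chi=1$ on
$J$, and $\chi=0$ outside $J_s$. The derivative of each uniform density is a
measure of total variation $2(m+1)/s\le4m/s$, so
\[
|\chi^{(j)}|\le(4m/s)^j,\qquad 0\le j\le m.
\]
Put $\varphi_\xi(u)=\chi(u)e^{i\xi u}$ and
$\gamma_n=\E[\varphi_\xi(U)P_n(U)]$. By Lemma \ref{kibble}(iii),
\begin{equation}\label{expand}
\E[\varphi_\xi(U)\overline{\varphi_\xi(V)}]=\sum_{n\ge0}r^n|\gamma_n|^2,
\qquad\sum_{n\ge0}|\gamma_n|^2\le1 .
\end{equation}

The function $\psi_n(z)=P_n(z)z^{\beta-1}e^{-z}/\Gamma(\beta)$ is analytic in
the right half-plane. By \eqref{lag} and \eqref{cosh},
\[
|P_n(z)|\le((\beta)_n/n!)^{1/2}e^{2\sqrt{n|z|}},
\]
and $(\beta)_n/n!$ grows at most polynomially. Hence
$|\psi_n|\le C_1e^{C_1\sqrt n}$ on the closed complex $2s$-neighborhood of $J$.
Here and below, $C_1$ and $C_2$ depend only on $\beta$ and $J$. Cauchy's
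estimate gives $|\psi_n^{(j)}|\le(m/s)^jC_1e^{C_1\sqrt n}$ on $J_s$ for
$j\le m$. By the Leibniz rule,
\[
|(\chi\psi_n)^{(m)}|\le(5m/s)^mC_1e^{C_1\sqrt n}.
\]
Integrating by parts $m$ times in
$\gamma_n=\int e^{i\xi u}\chi(u)\psi_n(u)\,du$, and noting that
$5m/(s\xi)\le1/e$, we get
\[
|\gamma_n|\le|J_s|\,e^{-m}\,C_1e^{C_1\sqrt n}\le C_2\,e^{-h\xi+C_1\sqrt n}.
\]
Take $\kappa=h/(4C_1)$. The terms of the first series in \eqref{expand} with
$n\le\kappa^2\xi^2$ add up to at most
$(1+\kappa^2\xi^2)C_2^2e^{-3h\xi/2}$, which is at most $c_0e^{-h\xi}$ for a
suitable $c_0\ge e$. The remaining terms add up to at most
$r^{\kappa^2\xi^2}\le e^{-\kappa^2\xi^2(1-r)}$.
\end{proof}

\begin{theorem}\label{point}
Let $\theta$ be a $\beta$-permanental process, $\beta>0$, on a countable metric
space $T$, and let $o\in T$. The following are equivalent:
\begin{itemize}
\item[\textup{(a)}] $\theta$ is continuous at $o$ with positive probability;
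\item[\textup{(b)}] $\theta$ is almost surely continuous at $o$;
\item[\textup{(c)}] $G$ is almost surely continuous at $o$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $T_n$ be the ball of center $o$ and radius $1/n$. Condition (c) is
equivalent to
\begin{equation}\label{goal}
\lim_{n\to\infty}\E\sup_{x\in T_n}G_x=0 .
\end{equation}
Indeed, \eqref{goal} implies (c) by \eqref{sym} and monotonicity. Conversely,
under (c), $G$ is bounded on some $T_n$ with positive probability, and
\eqref{goal} follows from (G.3) and dominated convergence.

Assume (c). Then $K(x,x)=\E G_x^2$ is continuous at $o$. By \eqref{goal},
Proposition \ref{subg} and (G.2), $\E\sup_{x\in T_n}|Z_x-Z_o|\to0$. This gives
(b), and (b) clearly implies (a).

Assume (a). By adding independent copies, we may suppose that $\beta\ge1/2$. Let
$2p>0$ be the probability that $\theta$ is continuous at $o$. We first claim
that
\begin{equation}\label{L2}
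\delta(o,x)\to0\qquad\text{as }x\to o .
\end{equation}
Let $x_j\to o$ and let $(a,b_j,r_j)$ be the parameters of
$(\theta_o,\theta_{x_j})$ in Lemma \ref{kibble}(i). The sequence $b_j$ is
bounded, since otherwise $\theta_{x_j}\to\infty$ in probability along a
subsequence. Consider any subsequence along which $(b_j,r_j)\to(b,r)$. Along it,
$(\theta_o,\theta_{x_j})$ converges in law to $(aU,bV)$ for an $r$-pair $(U,V)$.
By Fatou's lemma and the portmanteau theorem,
$\PP(|aU-bV|\le\varepsilon)\ge2p$ for every $\varepsilon>0$, so that
$\PP(aU=bV)>0$. Now $U,V>0$, and $(U,V)$ has a joint density if $r<1$. Hence
either $a=b=0$, or $a=b$ and $r=1$. In both cases $\delta(o,x_j)\to0$ along the
subsequence, by \eqref{delta}. This proves \eqref{L2}. In particular, $K(x,x)$
is continuous at $o$.

Suppose that $K(o,o)=0$, so that $\theta_o=0$. For each $\varepsilon>0$ and all
large $n$, we have $\PP(\sup_{T_n}\sqrt{\theta_x}\le\varepsilon)\ge p$. Since
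$\sup_{T_n}K(x,x)\to0$, Theorem \ref{bounded}(i) gives
$\limsup_n\E\sup_{T_n}|G_x|\le C\varepsilon$. Hence \eqref{goal} holds.

Suppose that $K(o,o)>0$. Near $o$, the process $\theta_x/K(x,x)$ is permanental
with kernel $K(x,y)/\sqrt{K(x,x)K(y,y)}$ and reference process
$G_x/\sqrt{K(x,x)}$. This normalization affects neither (a) nor (c), so we may
assume that $K(x,x)=1$ for all $x$. Then $(\theta_x,\theta_y)$ is an $r$-pair
with $1-r=\delta(x,y)^2/2$.

As $\theta_o>0$ almost surely, there is a compact interval $J\subset(0,\infty)$
such that, with probability greater than $p$, $\theta$ is continuous at $o$ and
$\theta_o$ is interior to $J$. Let $c_0,\kappa,h,\varphi_\xi$ be given by Lemma
\ref{cut}, and fix $0<\varepsilon<h/(2\pi)$. For all large $n$, the event
\[
A_n=\{\theta_x\in J\text{ and }|\theta_x-\theta_o|\le\varepsilon
\text{ for all }x\in T_n\}
\]
has probability at least $p$. Put $\rho=\kappa\delta/\sqrt2$ and
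$f_x(\xi)=\varphi_\xi(\theta_x)$. By \eqref{L2}, the $\rho$-diameter of $T_n$ is
at most some $D_n>0$ with $D_n\to0$. On $A_n$, and for $x\in T_n$, $f_x$ is the
characteristic function of the unit mass at $\theta_x$. So, on every finite
subset of $T_n$, (M.1) holds with $\ell=2\varepsilon$ and (M.2) holds by
\eqref{cutbound}. The corresponding constant
\[
\Lambda_n=2\pi\varepsilon+2D_n\sqrt{\log(3ec_0/p)}
\]
is less than $h$ for large $n$. Theorem \ref{main} and (G.1) now give
\[
\limsup_{n\to\infty}\E\sup_{x\in T_n}G_x\le C\varepsilon/\kappa .
\]
Since $\kappa$ does not depend on $\varepsilon$, we obtain \eqref{goal}.
\end{proof}

\begin{theorem}\label{cont}
Let $\theta$ be a $\beta$-permanental process, $\beta>0$, on a compact metric
space $T$. The following are equivalent:
\begin{itemize}
\item[\textup{(a)}] $\theta$ has a continuous version;
\item[\textup{(b)}] $G$ has a continuous version;
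\item[\textup{(c)}] $d$ is continuous on $T\times T$ and some probability
measure on $T$ satisfies \eqref{mm}.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem \ref{point} and (G.4) show that (a) implies (b). Under (b), the function
$K(x,x)$ is continuous, and $Z$ has a continuous version by Proposition
\ref{subg} and (G.2). This gives (a).

By Talagrand's theorem \cite{T87}, (b) is equivalent to (c) with $\delta$ in
place of $d$. By \eqref{ref}, the replacement does not affect \eqref{mm}. If $d$
is continuous, then so is the pseudo-metric $\delta$, again by \eqref{ref}. If
$\delta$ is continuous, then so are $S$ and $K(x,x)=S(x,x)$, and hence so is $d$
by \eqref{S}.
\end{proof}

\begin{remark}
Let $K(x,y)=u(y-x)$, where $u$ is a bounded continuous $1$-potential density of
a real L\'evy process. Then $G$ is stationary. Since $0\le u\le u(0)$, the
quantity $\delta(0,z)^2=2(u(0)^2-u(z)u(-z))/u(0)$ lies between
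$2u(0)-u(z)-u(-z)$ and twice this number. The Dudley--Fernique theorem
\cite[Chapter 13]{LT} therefore yields a dichotomy. If the entropy integral of
$[0,1]$ for the distance $(2u(0)-u(x-y)-u(y-x))^{1/2}$ is finite, then $\theta$
has a continuous version. Otherwise $\theta$ is almost surely unbounded on the
rationals of every interval.
\end{remark}

\section{Permanental processes associated with semi-Dirichlet forms}
\label{sec6}

Let $(\form,\dom)$ be a regular symmetric Dirichlet form on $L^2(E;m)$ in the
sense of \cite{FOT}, and let $\eta$ be a bilinear form on $\dom$. A subscript
$\alpha$ on a form means that $\alpha$ times the inner product of $L^2(E;m)$ is
added. We assume that, for some positive $\alpha,c_1,c_2,c_3$ and all
$u,v\in\dom$:
\begin{itemize}
\item[(F.1)] $c_1\form_1(u,u)\le\eta_\alpha(u,u)\le c_2\form_1(u,u)$;
\item[(F.2)] $|\eta_\alpha(u,v)|\le
c_3\,\eta_\alpha(u,u)^{1/2}\eta_\alpha(v,v)^{1/2}$;
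\item[(F.3)] $\eta(u^+\wedge1,u-u^+\wedge1)\ge0$.
\end{itemize}
In the terminology of \cite{FU}, $\eta$ is a regular lower bounded
semi-Dirichlet form with reference form $\form$. By \cite[Theorem 2.1]{FU},
these conditions hold for large $\alpha$ if $\eta$ is generated by a jump kernel
$k$ satisfying (2.1)--(2.4) of that paper and $\form$ is generated by its
symmetric part $k_s$.

We assume further that every point has positive $\form$-capacity. Each
$u\in\dom$ then has exactly one quasi-continuous version, which we always use,
and $u\mapsto u(x)$ is $\form_1$-continuous \cite[Section 2.1]{FOT}. For a
finitely supported function $\nu$ on $E$, write
$\langle\nu,v\rangle=\sum_x\nu(x)v(x)$. The Lax--Milgram theorem provides
$g_\nu\in\dom$ with
\[
\eta_\alpha(g_\nu,v)=\langle\nu,v\rangle,\qquad v\in\dom.
\]
The \emph{Green function} of $\eta_\alpha$ is $K(x,y)=g_{1_y}(x)$. It satisfies
\begin{equation}\label{energy}
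K[\nu,\nu']:=\sum_{x,y}\nu(x)K(x,y)\nu'(y)=\eta_\alpha(g_\nu,g_{\nu'}).
\end{equation}
Let $K^0$ be the Green function of $\form_1$. The \emph{free field} of the
reference form is the centered Gaussian process $G^0$ with covariance $K^0$.

\begin{lemma}\label{exist}
The function $K$ is nonnegative, and it is the kernel of a $\beta$-permanental
process for every $\beta>0$.
\end{lemma}

\begin{proof}
Let $F\subset E$ be finite. By regularity, elements of $\dom$ take arbitrary
values on $F$. So $g_\nu\ne0$ for $\nu\neq0$, and \eqref{energy} shows that the
symmetric part of $K_F$ is positive definite. Thus $M=K_F^{-1}$ exists and its
eigenvalues have positive real parts.

Applying (F.3) to $u/n$ and letting $n\to\infty$, we get
$\eta_\alpha(u^+,u^-)\le0$ for all $u\in\dom$. Fix distinct $x,y\in F$. With
$\nu=M(\cdot,y)$ we have $g_\nu=1_y$ on $F$. Choose $v\in\dom$ with $v=1_x$ on
$F$ and put $u=g_\nu-\varepsilon v$, where $\varepsilon>0$. Then
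$u^-=\varepsilon1_x$ on $F$, and so, by (F.2),
\[
\varepsilon M(x,y)=\eta_\alpha(g_\nu,u^-)
\le-\eta_\alpha(u^-,u^-)+\varepsilon\eta_\alpha(v,u^-)
\le\tfrac14\varepsilon^2c_3^2\,\eta_\alpha(v,v).
\]
Letting $\varepsilon\downarrow0$ gives $M(x,y)\le0$. Hence $M$ is a nonsingular
$M$-matrix. The inverse of such a matrix has nonnegative entries and makes the
right-hand side of \eqref{def} a Laplace transform for every $\beta>0$ (see
\cite{EK,MR17}). These laws are consistent as $F$ varies.
\end{proof}

\begin{theorem}\label{forms}
Let $\theta$ be the $\beta$-permanental process whose kernel is the Green
function of $\eta_\alpha$. There is a constant $c_4$, depending only on
$\beta,c_1,c_2,c_3$, such that for every countable $T\subset E$
\[
c_4^{-1}\,\E\sup_{x\in T}|G^0_x|\le\E\sup_{x\in T}\sqrt{\theta_x}
\le c_4\,\E\sup_{x\in T}|G^0_x| .
\]
The process $\theta$ is almost surely bounded on $T$ if and only if $G^0$ is. It
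has a continuous version on a compact subset of $E$ if and only if $G^0$ has
one.
\end{theorem}

\begin{proof}
We have $K^0[\nu,\nu]=\sup_{v\ne0}\langle\nu,v\rangle^2/\form_1(v,v)$ and
$\langle\nu,v\rangle=\eta_\alpha(g_\nu,v)$. Taking $v=g_\nu$ for the lower
bound, and using (F.1) and (F.2), we get
\begin{equation}\label{green}
c_1K[\nu,\nu]\le K^0[\nu,\nu]\le c_2c_3^2\,K[\nu,\nu].
\end{equation}
Fix $x\ne y$ and let $a,b>0$ be as in Section \ref{sec2}. Put $\nu=1_x-1_y$ and
$\Delta=K[\nu,\nu]=a+b-2K_s(x,y)$. By \eqref{S},
\[
\delta(x,y)^2=\Bigl(a+b-\frac{2K_s(x,y)^2}{\sqrt{ab}}\Bigr)
+\frac{2K_a(x,y)^2}{\sqrt{ab}} .
\]
Since $0\le K_s(x,y)\le\sqrt{ab}$, the computation leading to \eqref{ref} shows
that the term in parentheses lies between $\Delta$ and $2\Delta$. For the other
term, note that $2K_a(x,y)=K[\nu,1_y]-K[1_y,\nu]$. So \eqref{energy} and (F.2)
give $|K_a(x,y)|\le c_3\sqrt{\Delta b}$, and in the same way
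$|K_a(x,y)|\le c_3\sqrt{\Delta a}$. Therefore
\[
\Delta\le\delta(x,y)^2\le2(1+c_3^2)\Delta .
\]
Together with \eqref{green} and $\E G_x^2=K[1_x,1_x]$, this shows that the
canonical distances of $G$ and $G^0$ are comparable on $E\cup\{\partial\}$. By
(G.2), these two processes have comparable expected suprema of their absolute
values, and they are continuous together. The assertions now follow from (G.3)
and Theorems \ref{bounded} and \ref{cont}.
\end{proof}

We end with an example. Let $E=\mathbb R$ with Lebesgue measure and let $s>1$.
Let $k\ge0$ be a Borel kernel that vanishes for $|x-y|\ge1$ and whose symmetric
and anti-symmetric parts satisfy
\[
k_s(x,y)\asymp\frac1{|x-y|^2}\Bigl(\log\frac e{|x-y|}\Bigr)^s,\qquad
|k_a(x,y)|\le\frac{\mathrm{const}}{|x-y|^{5/4}},\qquad 0<|x-y|<1,
\]
where $\asymp$ denotes comparability up to constants. Conditions (2.1)--(2.4) of
\cite{FU} hold with their exponent $\gamma=1/2$. As reference form we may take
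the translation invariant form generated by the function to which $k_s$ is
comparable. Its symbol is of order $|\xi|(\log|\xi|)^s$ at infinity. So points
have positive capacity, and $G^0$ is stationary with
\[
\E(G^0_z-G^0_0)^2\asymp(\log(1/|z|))^{1-s}\qquad\text{for small }|z|.
\]
The square root of the metric entropy of an interval at scale $\varepsilon$ is
then of order $\varepsilon^{-1/(s-1)}$. By Theorem \ref{forms} and the
Dudley--Fernique theorem, $\theta$ has a continuous version if $s>2$. If
$1<s\le2$, it is almost surely unbounded on the rationals of every interval, in
view of Theorem \ref{bounded}(iii). This holds for every $\beta>0$ and requires
no continuity of $k$. In the critical case $s=2$, Sudakov's minoration stays
bounded at all scales, so the unboundedness cannot be detected at any single
scale.

\end{document}
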